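# Regular homomorphisms without odd cohomology

Claude

*Autonomous unpublished manuscript*

Keywords: algebraic cycles; regular homomorphisms; Abel–Jacobi maps. AMS classification: 14C25, 14C30, 14K30.

**Abstract**: *Let $X$ be a smooth complex projective variety of dimension $2p-1\ge 5$. We show that a multiple of its Abel–Jacobi map on algebraically trivial cycles of codimension $p$ factors through a regular homomorphism defined on the cycles of a very general hypersurface section of high degree. Consequently, every complex abelian variety is a regular quotient of the group of algebraically trivial 1-cycles on some fourfold all of whose intermediate Jacobians vanish.*

Regular homomorphisms were defined by Samuel [Sa] in order to extend the theory of the Picard and Albanese varieties to cycles of any codimension. In codimension 2, Murre proved that they all factor through the Abel–Jacobi map ([M1], [Ka]), and he asked whether this holds in general ([M2], p. 132). Ottem and Suzuki [OS] showed that it can fail by an isogeny. Their example is accounted for by Walker's lift [Wa] of the Abel–Jacobi map, and Suzuki ([Su], §3) asks whether that lift is universal.

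Underneath these questions lies a more basic one. Must the abelian varieties obtained from the cycles of $Y$ be built from factors of the intermediate Jacobians of $Y$? In particular, do they vanish when $Y$ has no odd cohomology? We show that they need not, even for a complete intersection of dimension 4.

Our abelian varieties come from an ambient variety $X$, of which $Y$ is a hypersurface section. Nori's connectivity theorem attaches to each family of cycles on $Y$ a cohomology class on $X$; we recall this in §1. The class has rational coefficients, so by itself it only gives a map with values in $J^p(X)\otimes\mathbf Q$.

The main point is that the denominators are bounded independently of the family, including for families over nodal curves: see Theorem 1 of §2. We obtain the bound by testing the class against the vanishing tori of a maximal degeneration of $Y$. The regular homomorphism is constructed in §3. For the precise statement, see Theorem 2 of §3 and its corollary, which covers all dimensions and codimensions not excluded by the theorems on Picard and Albanese varieties and by Murre's theorem.

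## §1. Reminders on regular homomorphisms and on Nori's theorem

For a smooth complex projective variety $Y$, let $A^p(Y)\subset CH^p(Y)$ be the group of algebraically trivial classes. A homomorphism $\varphi$ from $A^p(Y)$ to an abelian variety $B$ is *regular* if the map
$$w\mapsto\varphi(z_w-z_{w_0})$$
is a morphism for every pointed smooth connected projective variety $(W,w_0)$ and every $z\in CH^p(Y\times W)$. If $\varphi$ is moreover surjective, we call $B$ a *regular quotient* of $A^p(Y)$.

The basic example is the Abel–Jacobi map
$$AJ:A^p(Y)\to J^p(Y)=\mathrm{Ext}^1_{MHS}\big(\mathbf Z,\ H^{2p-1}(Y,\mathbf Z(p))/\mathrm{tors}\big),$$
whose image $J^p_a(Y)$ is an abelian variety. The point $AJ(z_w-z_{w_0})$ is the image of $w-w_0$ under the map $\mathrm{Alb}(W)\to J^p(Y)$ induced by the Künneth component $H_1(W)\to H^{2p-1}(Y)(p)$ of the class of $z$ ([Vo], I, Ch. 12).

From now on we fix an integer $p\geq 3$, and put
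$$n=2p-2,\qquad\text{so that}\qquad p<n,\quad 2p+1\le 2n. \tag{0}$$
Let $X$ be a smooth connected projective variety of dimension $n+1$, with a very ample sheaf $\mathcal O(1)$. We write $H=H^{n+1}(X,\mathbf Q(p))$, and $H_{\mathbf Z}\subset H$ for the lattice of integral classes. Choose a finitely generated field $k\subset\mathbf C$ over which $X$, $\mathcal O(1)$ and a point $x\in X$ are defined.

Let $S$ be the $k$-variety of smooth members of $|\mathcal O(d)|$, and $\mathcal Y\subset X\times S$ the universal hypersurface. For $T\to S$, put $\mathcal Y_T=\mathcal Y\times_ST$. Unless the coefficients are finite or $\ell$-adic, cohomology means that of the complex points.

**Lemma 1** ([No], Theorem 4; [Vo], II, Theorem 8.1): *If $d$ is large enough, then for every smooth morphism $T\to S_{\mathbf C}$ with $T$ quasi-projective,*
$$H^i(X\times T,\mathcal Y_T;\mathbf Q)=0\qquad\text{for } i\le 2n.$$

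We fix such a $d$. We also require that $d\geq n+1$, and that $\Omega^{n+1}_X(d)$ have a section which does not vanish at $x$.

Finally, we fix a point $s\in S(\mathbf C)$ lying over the generic point of $S$; a very general point has this property. It gives an embedding of $K=k(S)$ into $\mathbf C$. *From now on, $Y$ denotes the $n$-dimensional hypersurface $\mathcal Y_s$.*

Any finite collection of complex varieties, morphisms and cycles is defined over a finitely generated extension $K'\subset\mathbf C$ of $K$. It then spreads out over an integral affine $k$-variety $T$ with function field $K'$, which we may shrink so that it is smooth over $S$. We call this a *model*. The original objects are the fibres at the point $t\in T(\mathbf C)$ given by $K'\subset\mathbf C$. The next lemma is the usual way of applying Lemma 1 to cycles (cf. [No], [GM]).

**Lemma 2**: *To every smooth quasi-projective variety $W$ and every $z\in CH^p(Y\times W)$ one can attach a morphism of mixed Hodge structures $\rho_z:H_1(W,\mathbf Q)\to H$, additive in $z$, such that:*

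*i) $\rho_{f^*z}=\rho_z\circ f_*$ for every morphism $f:W'\to W$ of such varieties;*

*ii) if $z$ is the restriction of $z'\in CH^p(X\times W)$, then $\rho_z$ is the Künneth component of the class of $z'$.*

*Proof*: Take a model, in which $W$ spreads out to a smooth $\mathcal W\to T$ and $z$ to a cycle on $\mathcal Y_{\mathcal W}$. By Lemma 1 and (0), the restriction
$$H^{2p}(X\times\mathcal W,\mathbf Q(p))\to H^{2p}(\mathcal Y_{\mathcal W},\mathbf Q(p))$$
is an isomorphism of mixed Hodge structures. So the class of the cycle comes from a unique Hodge class on $X\times\mathcal W$. Restrict this class to the fibre $X\times W$ at $t$, and let $\rho_z$ be its Künneth component.

Any two models are dominated by a third, over which any given rational equivalence, morphism $f$ or cycle $z'$ also spreads out. The uniqueness of the lift therefore gives the independence of the choices, the additivity, (i) and (ii).

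## §2. Bounding the denominators

By a *family* we mean a smooth connected projective curve $C$, together with a cycle $\Gamma$ of codimension $p$ on $Y\times C$ all of whose components dominate $C$. Each fibre $\Gamma_c$ is then a well-defined cycle on $Y$.

A *base* of the family is either the curve $D=C$, or the nodal curve $D$ obtained by identifying two distinct points $c,c'$ such that $\Gamma_c=\Gamma_{c'}$ as cycles. In both cases, $H_1(C,\mathbf Z)\subset H_1(D,\mathbf Z)$.

**Theorem 1**: *There is an integer $N\geq1$, depending only on $(X,Y)$, with the following property. For every family $(C,\Gamma)$ and every base $D$, the map $\rho_\Gamma$ extends to a morphism of mixed Hodge structures $\rho:H_1(D,\mathbf Q)\to H$ such that*
$$N\rho\big(H_1(D,\mathbf Z)\big)\subset H_{\mathbf Z}.$$

*Proof*: The support of $\Gamma$ has dimension at most $n+1-p<n$. The complement $Y^\circ$ of its projection to $Y$ is therefore a dense open subset. We first lift $\rho$ to the cohomology of the pair $(X,Y^\circ)$. Recall that the relative cohomology of any morphism of varieties carries a functorial mixed Hodge structure ([De], 8.3), and is compatible with its étale counterpart.

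**Lemma 3**: *There exist a finitely generated field of definition $K'\supset K$ for $D$ and $Y^\circ$, and a morphism of mixed Hodge structures*
$$\sigma:H_1(D,\mathbf Q)\to H^{n+1}(X,Y^\circ;\mathbf Q(p)),$$
*such that:*

*i) its composite $\rho$ with the map to $H$ extends $\rho_\Gamma$;*

*ii) its composite with the map to $H^{n+1}(Y,Y^\circ;\mathbf Q(p))$ sends integral classes to integral classes;*

*iii) for every prime $\ell$, the map $\sigma\otimes\mathbf Q_\ell$ commutes with $\mathrm{Gal}(\overline{K'}/K')$.*

*Proof of Lemma 3*: We treat the nodal case. The case $D=C$ is the same, without the gluing.

Choose a model. It consists of a smooth projective curve $\mathcal C\to T$, two disjoint sections $c,c'$, the finite map $\nu:\mathcal C\to\mathcal D$ which identifies them, and a cycle on $\mathcal Y_{\mathcal C}$, still denoted by $\Gamma$. We may assume that the components of $\Gamma$ are flat over $\mathcal C$, and that $c^*\Gamma=c'^*\Gamma$.

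Let $G\subset\mathcal Y_{\mathcal D}$ be the image of the support of $\Gamma$, and $G_0\subset\mathcal Y_T$ its fibre along the node. The sequence of sheaves
$$0\to\mathbf Z\to\nu_*\mathbf Z\to\mathbf Z_{\rm node}\to0 \tag{1}$$
gives an exact sequence, with coefficients in $\mathbf Z(p)$:
$$H^{2p-1}_{G_0}(\mathcal Y_T)\to H^{2p}_G(\mathcal Y_{\mathcal D})\xrightarrow{\ \nu^*\ }H^{2p}_{\nu^{-1}G}(\mathcal Y_{\mathcal C})\xrightarrow{\ c^*-c'^*\ }H^{2p}_{G_0}(\mathcal Y_T).$$
The first group vanishes, because $G_0$ has codimension at least $p$ in a smooth variety. The last map kills the class of $\Gamma$. So this class is $\nu^*\kappa$ for a unique integral class $\kappa$. As $\nu^*$ is an injective morphism of mixed Hodge structures, $\kappa$ is a Hodge class.

By (1), and by Lemma 1 applied to $\mathcal C$ and to $T$, we have $H^i(X\times\mathcal D,\mathcal Y_{\mathcal D};\mathbf Q)=0$ for $i\le2n$. In view of (0), the exact sequence of a triple gives an isomorphism
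$$H^{2p}(X\times\mathcal D,\ \mathcal Y_{\mathcal D}\setminus G;\ \mathbf Q(p))\xrightarrow{\ \sim\ }H^{2p}_G(\mathcal Y_{\mathcal D},\mathbf Q(p)).$$
Let $\xi$ be the preimage of $\kappa$. It is a Hodge class. Restrict it to the pair $(X\times D,\,Y^\circ\times D)$ in the fibre at $t$, and define $\sigma$ as its Künneth component.

The image of $\xi$ in $H^{2p}(X\times\mathcal C)$ restricts to the class of $\Gamma$ on $\mathcal Y_{\mathcal C}$, which proves (i). The composite in (ii) is the slant product with the restriction of the integral class $\kappa$.

Finally, the $\ell$-adic class of $\Gamma$ over $\bar k$ is invariant under $\mathrm{Gal}(\bar k/k)$. By uniqueness, so are $\kappa$ and $\xi$. Restriction to the geometric generic fibre commutes with $\mathrm{Gal}(\overline{K'}/K')$, which proves (iii), and Lemma 3.

Now put $U=H^{n+1}(X,Y;\mathbf Z)$. For every dense open subset $Y^\circ\subset Y$, we have an exact sequence
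$$U\xrightarrow{\ j\ }H^{n+1}(X,Y^\circ;\mathbf Z)\to H^{n+1}(Y,Y^\circ;\mathbf Z)\to H^{n+2}(X,Y;\mathbf Z). \tag{2}$$
We omit Tate twists when only lattices are concerned.

Call a linear form $\lambda:U\to\mathbf Z_\ell$ *admissible* if, for all data $(D,Y^\circ,K',\sigma)$ as in Lemma 3, there is a linear form $b:H^{n+1}(X,Y^\circ;\mathbf Z_\ell)\to\mathbf Z_\ell$ such that
$$b\circ j=\lambda\qquad\text{and}\qquad b\circ\sigma=0 .$$
The admissible forms make up a $\mathbf Z_\ell$-module.

**Lemma 4**: *There is an integer $N_0\geq1$, independent of $\ell$, such that every element of $N_0\,\mathrm{Hom}(U,\mathbf Z_\ell)$ is admissible.*

The proof follows a principle due to Bloch and Esnault [BE]: a valuation shows that some cohomology survives at the generic point, and monodromy does the rest. They use reduction modulo a prime. We use a degeneration in characteristic zero, which treats all $\ell$ at once.

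*Proof of Lemma 4*:

*a) The degeneration.* Choose sections $l,l_0,\dots,l_n$ of $\mathcal O(1)$ over $k$ such that $l(x)\ne0$ and the $l_i/l$ form a regular system of parameters at $x$. Put
$$f_0=l_0\cdots l_n\,l^{\,d-n-1}.$$
Let $f_1$ be the generic section of $\mathcal O(d)$, defined over a purely transcendental extension $k_1$ of $k$. If $\tau$ is a further indeterminate, the hypersurface $f_0=\tau f_1$ is generic over $k$. It therefore defines an embedding $K\subset k_1(\tau)$.

The functions
$$x_0=l_0\,l^{\,d-1}/f_1,\qquad x_i=l_i/l\quad(1\le i\le n)$$
are étale coordinates on $X_{k_1}$ centred at $x$. In these coordinates, the hypersurface has the equation
$$x_0x_1\cdots x_n=\tau. \tag{3}$$

Let $\Omega_1$ be an algebraic closure of $k_1((\tau))$, let $\overline K$ be the algebraic closure of $K$ in $\mathbf C$, and let $\iota:\overline K\to\Omega_1$ be any $K$-embedding. We shall attach an admissible form $\lambda_\iota$ to $\iota$.

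Let $(D,Y^\circ,K',\sigma)$ be given. Adjoin to $k_1$ as many indeterminates as the transcendence degree of $K'/K$, and call the resulting field $k_2$. Let $\Omega\supset\Omega_1$ be an algebraic closure of $k_2((\tau))$. Then $\iota$ extends to an embedding $\overline{K'}\to\Omega$, which maps $K'$ into a finite extension $E$ of $k_2((\tau))$. We use this embedding to compute étale cohomology over $\Omega$. The map $\sigma\otimes\mathbf Q_\ell$ then commutes with $\mathrm{Gal}(\Omega/E)$.

*b) The residue.* Let $v$ be the valuation of $\Omega$ with $v(\tau)=1$. Fix positive real numbers $\alpha_1,\dots,\alpha_n$ with sum less than $1$, such that $1,\alpha_1,\dots,\alpha_n$ are linearly independent over $\mathbf Q$. Extend $v$ to the rational function field $\Omega(x_1,\dots,x_n)$ by
$$v\Big(\sum a_mx^m\Big)=\min_m\big(v(a_m)+\langle m,\alpha\rangle\big).$$
Let $F$ be the completion and $R$ its valuation ring.

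The residue field is algebraically closed of characteristic zero, and the value group is $\mathbf Q\oplus\mathbf Z^n$. Hence $R$ is strictly henselian, and $\mathrm{Gal}(\overline F/F)=\widehat{\mathbf Z}(1)^n$, acting on the roots of $x_1,\dots,x_n$. It follows that
$$H^{n+1}(\mathrm{Spec}\,R,\ \mathrm{Spec}\,F;\ \mathbf Z/\ell^r(n))=H^n(F,\mathbf Z/\ell^r(n))$$
is free of rank one over $\mathbf Z/\ell^r$, generated by the cup product $(x_1)\cup\dots\cup(x_n)$ of Kummer classes. The group $\mathrm{Gal}(\Omega/E)$ acts on $F$ and on $R$, fixing the $x_i$. So it fixes this generator.

The elements $\tau/(x_1\cdots x_n),x_1,\dots,x_n$ lie in the maximal ideal of $R$. By Hensel's lemma, they are the coordinates of a unique point $y\in X(R)$ reducing to $x$. By uniqueness, $y$ is Galois invariant.

By (3), the corresponding $F$-point lies on $Y_\Omega$. It maps to the generic point of $Y_\Omega$, since $x_1,\dots,x_n$ are algebraically independent over $\Omega$. In particular it lies in $Y^\circ_\Omega$. Writing $\bar k\subset R$ for the algebraic closure of $k$ in $\Omega$, we obtain an equivariant commutative square
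$$\begin{array}{ccc}\mathrm{Spec}\,F&\longrightarrow&Y^\circ_\Omega\\ \downarrow&&\downarrow\\ \mathrm{Spec}\,R&\xrightarrow{\ y\ }&X_{\bar k}.\end{array}$$
Since $X_{\bar k}$ and $X_\Omega$ have the same cohomology, the relative cohomology of the right-hand arrow is that of $(X_\Omega,Y^\circ_\Omega)$. Pulling back and passing to the limit over $r$ gives a $\mathrm{Gal}(\Omega/E)$-equivariant map
$$b:H^{n+1}(X,Y^\circ;\mathbf Z_\ell)\to\mathbf Z_\ell(-n).$$

The form $\lambda_\iota=b\circ j$ is given by the same construction with $Y^\circ=Y$. It depends only on $\iota$, because replacing $\Omega_1$ by $\Omega$ preserves both $y$ and the generator of $H^n(F)$.

The composite $b\circ\sigma$ is a $\mathrm{Gal}(\Omega/E)$-invariant element of $H^1(D_\Omega,\mathbf Q_\ell(p-n))$. Since $p<n$, it vanishes by Lemma A.1 of the appendix. Thus $\lambda_\iota$ is admissible, for any choice of a generator of $\mathbf Z_\ell(-n)$.

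*c) Monodromy.* Let $\pi=\pi_1(S(\mathbf C),s)$, and let $V\subset U_{\mathbf Q}$ be the image of the coboundary $\delta:H^n(Y,\mathbf Q)\to U_{\mathbf Q}$. We use three facts.

- The quotient $U_{\mathbf Q}/V$ embeds in $H^{n+1}(X,\mathbf Q)$, so $\pi$ acts trivially on it.
- The representation $V=H^n(Y,\mathbf Q)/H^n(X,\mathbf Q)$ is isomorphic to the vanishing cohomology. It is therefore irreducible ([Vo], II, Theorem 3.27).
- We have $U_{\mathbf Q}^\pi=0$. Indeed, $H^i(X,Y)=0$ for $i\le n$ by the Lefschetz theorem. The Leray spectral sequence then identifies $U_{\mathbf Q}^\pi$ with $H^{n+1}(X\times S,\mathcal Y;\mathbf Q)$, which vanishes by Lemma 1.

Take $\iota$ and $\theta\in H_n(Y,\mathbf Z)$ as in Lemma A.2 of the appendix. Choose $\beta\in H_{n+1}(X,Y;\mathbf Z)$ with boundary $\theta$, and view it as a linear form $U\to\mathbf Z$. It does not depend on $\ell$. Its restriction to $V$ is non-zero, and agrees with that of $\lambda_\iota$ up to an $\ell$-adic unit.

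Every $g\in\pi$ acts on $U\otimes\mathbf Z_\ell$ as some element of $\mathrm{Gal}(\overline K/K)$ does. So $\lambda_\iota\circ g$ is of the form $\lambda_{\iota'}$, and is admissible. Since $(g-1)U_{\mathbf Q}\subset V$, the forms $\lambda_\iota\circ(g-1)$ and $\beta\circ(g-1)$ agree up to a unit. Hence the integral forms
$$\beta\circ(g-1),\qquad g\in\pi,$$
are admissible for every $\ell$. It remains to show that they generate a subgroup of finite index in $\mathrm{Hom}(U,\mathbf Z)$; we can then take this index for $N_0$.

Let $U_0\subset U_{\mathbf Q}$ be their common kernel. It is stable under $\pi$, because $(g-1)g'=(gg'-1)-(g'-1)$. If $U_0$ contained $V$, then $\beta$ would be a non-zero invariant form on the irreducible representation $V$. This would make $V$ trivial and non-zero, contrary to $U_{\mathbf Q}^\pi=0$. Therefore $U_0\cap V=0$. So $U_0$ embeds in $U_{\mathbf Q}/V$, consists of invariants, and vanishes. This proves Lemma 4.

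*End of the proof of Theorem 1*: Let $e$ be the exponent of the torsion subgroup of $H^{n+2}(X,Y;\mathbf Z)$, and put $N=eN_0$. Take $\sigma$ and $\rho$ as in Lemma 3, and let $\gamma\in H_1(D,\mathbf Z)$.

By Lemma 3.ii, the image of $\sigma(\gamma)$ in $H^{n+1}(Y,Y^\circ;\mathbf Q)$ comes from an integral class $\mu$. Since $\mu$ lifts rationally, its image in the last group of (2) is torsion. So $e\mu$ lifts to a class $a\in H^{n+1}(X,Y^\circ;\mathbf Z)$, and
$$e\,\sigma(\gamma)=a+j(u)\qquad\text{for some }u\in U_{\mathbf Q}.$$
Let $\lambda$ be admissible, with extension $b$. Applying $b$ to this equality gives
$$\lambda(u)=-b(a)\in\mathbf Z_\ell .$$
By Lemma 4, $N_0u$ is integral at every prime $\ell$, hence integral. So $N\sigma(\gamma)$ is integral, and so is its image $N\rho(\gamma)$.

## §3. Application to regular homomorphisms

**Theorem 2**: *Let $p\geq3$, and let $X$ be a smooth connected complex projective variety of dimension $2p-1$, with a very ample sheaf $\mathcal O(1)$. Let $Y$ be a very general member of $|\mathcal O(d)|$, with $d$ large enough. Then there exist an integer $N'\geq1$ and a regular homomorphism*
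$$\varphi:A^p(Y)\longrightarrow J^p_a(X)$$
*such that*
$$\varphi(\alpha|_Y)=N'\cdot AJ(\alpha)\qquad\text{for all }\alpha\in A^p(X).$$
*In particular, $J^p_a(X)$ is a regular quotient of $A^p(Y)$.*

Let $N$ be as in Theorem 1. For a family $(C,\Gamma)$, the case $D=C$ shows that $N\rho_\Gamma:H_1(C,\mathbf Z)\to H_{\mathbf Z}$ is a morphism of integral Hodge structures. It induces a homomorphism of complex tori
$$h_\Gamma:J(C)\to J^p(X).$$
The nodal case allows us to glue these homomorphisms.

**Lemma 5**: *If $\Gamma_c=\Gamma_{c'}$ as cycles, then $h_\Gamma(c-c')=0$.*

*Proof*: We may assume $c\ne c'$. Let $D$ be the corresponding nodal curve. The extension
$$0\to H_1(C,\mathbf Z)\to H_1(D,\mathbf Z)\to\mathbf Z\to0$$
has class $\pm(c-c')$ in $\mathrm{Ext}^1_{MHS}(\mathbf Z,H_1(C,\mathbf Z))=J(C)$; see [Ca], or [De], 10.3. By Theorem 1, $N\rho_\Gamma$ extends to a morphism of integral mixed Hodge structures on the middle term. So the push-out of the extension by $N\rho_\Gamma$ splits.

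*Proof of Theorem 2*:

*i) Construction.* Every element of $A^p(Y)$ is represented by a finite sum $\sum_i(\Gamma_{i,c_i}-\Gamma_{i,c'_i})$, where the $(C_i,\Gamma_i)$ are families ([Fu], 10.3.2). We wish to send it to
$$\sum_i h_{\Gamma_i}(c_i-c'_i)\in J^p(X). \tag{4}$$
We must check that (4) vanishes when the sum is rationally equivalent to zero.

A rationally trivial cycle has the form $\Gamma_0-\Gamma_\infty$ for a family over $\mathbf P^1$ ([Fu], 1.6), and such a family contributes nothing to (4). We may therefore assume that the sum vanishes as a cycle. We may also assume that $c_i\neq c'_i$ for all $i$.

Let $C$ be the normalization of an irreducible curve in $\prod C_i$ through the points $(c_i)$ and $(c'_i)$, and let $c,c'\in C$ lie above these points. The projections $f_i:C\to C_i$ are non-constant, so $\Gamma=\sum f_i^*\Gamma_i$ is a family over $C$. It satisfies $\Gamma_c=\Gamma_{c'}$. By Lemma 2,
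$$h_\Gamma=\sum_i h_{\Gamma_i}\circ f_{i*}.$$
So (4) equals $h_\Gamma(c-c')$, which vanishes by Lemma 5.

We have thus defined a homomorphism $\psi:A^p(Y)\to J^p(X)$. Its image $B_Y$ is the sum of the subtori $h_\Gamma(J(C))$. Finitely many of them suffice, so $B_Y$ is an abelian variety.

*ii) Regularity.* Let $W$ be smooth, connected and projective, of positive dimension. Let $z\in CH^p(Y\times W)$ and $w,w_0\in W$. By the theorems of Bertini and Lefschetz, there is a smooth connected curve $i:C\hookrightarrow W$ through $w$ and $w_0$ such that $i_*:H_1(C,\mathbf Z)\to H_1(W,\mathbf Z)$ is onto.

Represent $i^*z$ by $\Gamma+\Gamma'$, where $\Gamma$ is a family and $\Gamma'$ is supported on finitely many fibres. The class of $\Gamma'$ restricts to zero on each fibre. Moreover $\rho_{\Gamma'}=0$, by Lemma 2.i applied to a dense open subset of $C$ over which $\Gamma'$ vanishes. Hence $\rho_z\circ i_*=\rho_\Gamma$.

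It follows that $N\rho_z$ is integral. It therefore induces a homomorphism $h_z:\mathrm{Alb}(W)\to B_Y$, which does not depend on $C$, and
$$\psi(z_w-z_{w_0})=h_\Gamma(w-w_0)=h_z(w-w_0). \tag{5}$$
The right-hand side is a morphism in $w$. So $\psi$ is regular.

*iii) Restricted cycles.* If $z$ is the restriction of $z'\in CH^p(X\times W)$, then (5) and Lemma 2.ii give
$$\psi(z_w-z_{w_0})=N\cdot AJ(z'_w-z'_{w_0}).$$
Thus $\psi(\alpha|_Y)=N\cdot AJ(\alpha)$ for all $\alpha\in A^p(X)$, and $J^p_a(X)\subset B_Y$.

By Poincaré's reducibility theorem, some homomorphism $B_Y\to J^p_a(X)$ restricts to multiplication by a positive integer on $J^p_a(X)$. Its composite with $\psi$ is the required $\varphi$.

Taking $p=3$, and choosing $X$ with odd cohomology in degree 5 only, we obtain:

**Corollary**: *Let $B$ be any complex abelian variety, and let $3\le q<m$. There is a smooth connected projective variety $Z$ of dimension $m$, all of whose odd Betti numbers vanish, such that $B$ is a regular quotient of $A^q(Z)$.*

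*Proof*: Choose a smooth curve $C$ whose Jacobian maps onto $B$. Resolving the singularities of a plane model, embed $C$ in a smooth rational surface $\Sigma$. Identify $C$ with $C\times\{o\}$ in $M=\Sigma\times\mathbf P^2$. It is then the zero scheme of a transversal section $\epsilon$ of the rank 3 bundle
$$\mathcal E=\mathcal O_\Sigma(C)\oplus\mathcal O_{\mathbf P^2}(1)^{\oplus2}.$$

We use the classical Cayley trick. Let $X$ be the variety of pairs $(a,L)$, where $a\in M$ and $L\subset\mathcal E_a$ is a plane containing $\epsilon(a)$. By transversality, $X$ is smooth of dimension 5. Its part over $C$ is a $\mathbf P^2$-bundle $P$, of codimension 2 in $X$. The complement $X\setminus P$ is a $\mathbf P^1$-bundle over $M\setminus C$.

For $i\le4$ we have $H^i(M\setminus C)=H^i(M)$. So $X\setminus P$ has no rational cohomology in degrees 1 and 3, and its $H^4$ comes from $X$. The Gysin sequence now shows that
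$$H^1(X,\mathbf Q)=H^3(X,\mathbf Q)=0,$$
and that $H^1(C,\mathbf Q)=H^1(P,\mathbf Q)\to H^5(X,\mathbf Q)$ is injective. The family of planes $P\to C$ thus induces a map $J(C)\to J^3_a(X)$ with finite kernel. Hence $B$ is a quotient of $J^3_a(X)$.

Let $Y\subset X$ be the fourfold of Theorem 2. Then $B$ is a regular quotient of $A^3(Y)$. The odd Betti numbers of $Y$ vanish, by the Lefschetz theorem and Poincaré duality.

Finally, take $Z=Y\times\mathbf P^{m-4}$. Since $0\le q-3\le m-4$, the projective bundle formula gives a surjection $A^q(Z)\to A^3(Y)$ induced by a correspondence. Composing with it preserves regularity.

The range of the corollary is optimal. For $q=1$, $2$ or $m$, the Abel–Jacobi map is universal, so the hypothesis on the Betti numbers forces $B=0$.

*Applications*:

1) Walker's lift of the Abel–Jacobi map ([Wa]; see also [Su], [ACV]) takes its values in an abelian variety isogenous to $J^q_a(Z)$. It is therefore zero on the varieties of the corollary, and the answer to Suzuki's question is negative, even up to isogeny. Likewise, Samuel's abelian equivalence, defined by the vanishing of all regular homomorphisms, is strictly finer than Abel–Jacobi equivalence, even modulo torsion. Walker had shown that his *morphic* Abel–Jacobi map detects some cycles in the kernel of the classical one, but the target of that map is not in general an abelian variety.

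The corollary says more than a failure of universality: the Hodge structure $H^1(B)$ does not occur, even up to a twist, in the cohomology of any power of $Z$. We make no claim on the existence of a universal regular homomorphism for these varieties.

2) Let $X\subset\mathbf P^6$ be a general cubic. Its intermediate Jacobian $J^3(X)$ has dimension 21, and is equal to $J^3_a(X)$ by Collino [Co]. Hence *for a very general complete intersection $Y\subset\mathbf P^6$ of type $(3,d)$, with $d$ large, the group $A^3(Y)$ has a regular quotient of dimension 21.*

Choose a curve $C$ and a cycle on $X\times C$ inducing a surjection $J(C)\to J^3(X)$. Let $B'\subset J(C)$ be an abelian subvariety on which this map is an isogeny. By Theorem 2, the resulting homomorphism $B'(\mathbf C)\to A^3(Y)$ has finite kernel. So $A^3(Y)$ contains $(\mathbf Q/\mathbf Z)^{42}$, although the target $H^5(Y,\mathbf Q/\mathbf Z)$ of Bloch's map on torsion cycles is zero. Torsion cycles invisible to the Abel–Jacobi map were constructed on other varieties by Totaro [To] and Schoen [Sc].

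Nori conjectures in [No] that $CH^3(X)\otimes\mathbf Q\to CH^3(Y)\otimes\mathbf Q$ is an isomorphism. That statement ignores torsion, so it does not directly yield Theorem 2. It does suggest that $\varphi$ is universal up to isogeny in this example, which we have not proved.

## Appendix

We prove here the two local statements used in Lemma 4.

**Lemma A.1**: *Let $E$ be a complete discretely valued field whose residue field is finitely generated over $\mathbf Q$, and let $\Omega$ be an algebraic closure of $E$. Let $D$ be a geometrically integral projective curve over $E$, smooth or with a single node. For $i>0$, the space $H^1(D_\Omega,\mathbf Q_\ell(-i))$ has no non-zero $\mathrm{Gal}(\Omega/E)$-invariant.*

*Proof*: We may replace $E$ by a finite extension. So we may assume that the branches at the node, if there is one, are rational, and that the Jacobian of the normalization has split semistable reduction.

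By [SGA7], Exp. IX, the representation $H^1(D_\Omega,\mathbf Q_\ell)$ then has a filtration with unramified graded pieces. They are sums of copies of $\mathbf Q_\ell$, of $\mathbf Q_\ell(-1)$, and of the $H^1$ of an abelian variety over the residue field.

Spread this abelian variety out over a finitely generated $\mathbf Z[1/\ell]$-algebra, and take a geometric Frobenius element at a closed point of norm $Q$. By Weil's theorem, its eigenvalues on the graded pieces have absolute value $1$, $Q$ or $Q^{1/2}$. After the twist by $-i$, they all have absolute value at least $Q^i>1$. So no graded piece has a non-zero invariant.

**Lemma A.2**: *With the notation of the proof of Lemma 4, there exist an embedding $\iota$ and a class $\theta\in H_n(Y,\mathbf Z)$ such that:*

*i) $\theta$ has infinite order, and its image in $H_n(X,\mathbf Z)$ is zero;*

*ii) for every $\ell$, the form $\lambda_\iota\circ\delta$ on $H^n(Y,\mathbf Z_\ell)$ is evaluation on $\theta$, up to a unit.*

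*Proof*: i) Embed $k_1$ in $\mathbf C$ over $k$. The equation $f_0=\tau f_1$ then defines a complex pencil $\mathcal Y'\subset X\times\mathbf A^1$, whose fibres $Y_\tau$ are smooth for small $\tau\ne0$. By (3), the Milnor fibre at $x$ retracts onto the real torus
$$\theta_\tau=\{\,|x_0|=\dots=|x_n|,\ \ x_0\cdots x_n=\tau\,\}\subset Y_\tau .$$
This torus lies in a ball of $X$, so its class in $H_n(X,\mathbf Z)$ is zero.

Let $\omega$ be a section of $\Omega_X^{n+1}(d)$ which does not vanish at $x$. Near $x$,
$$\frac{\omega}{f_0-\tau f_1}=\frac{\eta\;dx_0\wedge\dots\wedge dx_n}{x_0\cdots x_n-\tau},$$
where $\eta$ is a holomorphic function, independent of $\tau$, with $\eta(x)\neq0$. The residue of this form is a holomorphic $n$-form on $Y_\tau$, given near $x$ by
$$\pm\,\eta\ \frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}.$$
Its integral over $\theta_\tau$ tends to $\pm(2\pi\sqrt{-1})^n\eta(x)\ne0$ as $\tau\to0$. So $\theta_\tau$ has infinite order in $H_n(Y_\tau,\mathbf Z)$ for small $\tau$.

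Fix such a $\tau$. Let $\theta$ be the transport of $\theta_\tau$ to $Y$ along a path in $S(\mathbf C)$.

ii) The form $\lambda_\iota\circ\delta$ is, up to sign, the restriction map from $H^n(Y_{\Omega_1})$ to $H^n(F)$. It does not change if we replace $\Omega_1$ by the field $\Omega_{\mathbf C}$ of complex Puiseux series.

The point $(y,\tau)\in\mathcal Y'(R)$ reduces to $(x,0)$, and $R$ is strictly henselian. Hence $\mathrm{Spec}\,F\to Y_{\Omega_{\mathbf C}}$ factors through the algebraic Milnor fibre of the pencil at $x$. By (3) and [SGA7], Exp. I, 3.3, the group $H^n$ of this fibre, with coefficients in $\mathbf Z/\ell^r(n)$, is free of rank one with generator $(x_1)\cup\dots\cup(x_n)$. It therefore maps isomorphically to $H^n(F,\mathbf Z/\ell^r(n))$.

So $\lambda_\iota\circ\delta$ is the restriction to the stalk of the nearby cycles at $x$. The comparison theorem for nearby cycles ([SGA7], Exp. XIV) identifies this map with the restriction from $Y_\tau$ to the topological Milnor fibre, that is, with evaluation on $\theta_\tau$.

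In this comparison, the cohomology groups of $Y_{\Omega_{\mathbf C}}$ and of $Y_\tau$ are identified by an étale path between the corresponding geometric points of $S$. The path does not depend on $\ell$. Composing it with the path chosen in (i) gives an étale path between $\mathrm{Spec}\,\overline K\to S$ and $\mathrm{Spec}\,\Omega_{\mathbf C}\to S$.

Since $S$ is normal, $\mathrm{Gal}(\overline K/K)$ maps onto the étale fundamental group of $S$. Hence this path is induced by a $K$-embedding $\iota:\overline K\to\Omega_{\mathbf C}$. Its image is algebraic over $K$, so it lies in $\Omega_1$, and $\iota$ satisfies (ii).
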